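\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,graphicx}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\E}{\mathbb{E}}

\title{Fully Dynamic Steiner Forest with Constant Recourse\\ and an Optimal Randomized Competitive Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal trade-off between competitive ratio and recourse for randomized algorithms that maintain a Steiner forest in a metric space under insertions and deletions of demand pairs. With at most $n$ pairs present at any time and an oblivious adversary, we prove the following.
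\begin{itemize}
\item \textbf{Constant recourse.} In every metric space, we maintain an $O(\log\log n)$-competitive solution with $O(1)$ amortized edge changes per update.
\item \textbf{Larger recourse.} With $r\le n$ amortized edge changes per update, the ratio improves to $O(1+\log(\log n/\log r))$.
\item \textbf{Lower bound.} Every randomized algorithm with amortized recourse $r$ has ratio $\Omega(\log(\log n/\log r))$, even on the line.
\end{itemize}
The best published algorithm [ICALP'26] supports insertions only, and its ratio at constant recourse is $O(\log n)$. Our results settle, for randomized algorithms with amortized recourse, the fully dynamic case of a question of [SODA'14].
\end{abstract}

\section{Introduction}
We study the \emph{Steiner forest} problem in metric spaces, a basic problem in network design. The input is a set of pairs of points, called \emph{demands}, and the task is to find a set of edges of minimum total length that connects the two points of every demand. When all demands share a point, this is the Steiner tree problem. Offline, the primal-dual method gives a $2$-approximation~\cite{AKR,GW}.

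Demands on a real network come and go, and rewiring is expensive. This motivates the \emph{fully dynamic} model, introduced for Steiner trees by Imase and Waxman~\cite{IW}. Each update inserts or deletes one demand, and at most $n$ demands are present at any time, where $n$ is known. After each update, the algorithm must hold a set of edges that connects every current demand. An edge may join any two points seen so far, and its length is their distance. The algorithm has \emph{amortized recourse} $r$ if it inserts and deletes at most $rt$ edges during the first $t$ updates, for every $t$. It is \emph{$\alpha$-competitive} if, for every fixed update sequence and at every time, the expected length of its solution is at most $\alpha$ times the current optimum. Thus the adversary is oblivious.

\paragraph{Previous work.}
If demands are only inserted and edges can never be removed, the optimal ratio is $\Theta(\log n)$ for both Steiner trees~\cite{IW} and Steiner forests~\cite{BC}. For Steiner trees, a little recourse removes the logarithm. Under insertions, a constant ratio can be achieved with constant amortized recourse~\cite{MSVW}, and even with one swap per update~\cite{GGK}. In the fully dynamic model, {\L}\k{a}cki et al.~\cite{LOPSZ} achieved a constant ratio with recourse logarithmic in the aspect ratio, and Gupta and Kumar~\cite{GK} reduced the amortized recourse to $O(1)$.

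Gupta and Kumar asked for similar results for Steiner forests, and Gro\ss{} et al.~\cite{Gross} raised the problem again. Recently, Long, Mahabadi, Sarkar, and Tarnawski~\cite{LMST} treated the insertion-only case. For any $\lambda\in[1,\log n]$, they obtain ratio $O((\log n)/\lambda)$ with amortized recourse $O(\lambda)$. Their algorithm keeps certain edges forever, which is affordable because the optimum never decreases. This leaves the following question.
\begin{quote}
\emph{What competitive ratio can be achieved for fully dynamic Steiner forest with a constant number of edge changes per update, and how much do further changes help?}
\end{quote}

\paragraph{Our contributions.}
We answer both parts up to constant factors.

\begin{theorem}\label{thm:const}
There is a randomized $O(\log\log n)$-competitive algorithm for fully dynamic Steiner forest in any metric space with amortized recourse $O(1)$.
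\end{theorem}

\begin{theorem}\label{thm:trade}
There is a constant $r_0$ such that, for all $r_0\le r\le n$, there is a randomized $O(1+\log(\log n/\log r))$-competitive algorithm for fully dynamic Steiner forest in any metric space with amortized recourse $r$.
\end{theorem}

In both theorems, the recourse bound holds for every outcome of the random choices, and each update takes time polynomial in $n$.

\begin{theorem}\label{thm:lower}
Let $2\le r\le n$. Every randomized algorithm for fully dynamic Steiner forest with expected amortized recourse $r$ has competitive ratio $\Omega(\log(\log n/\log r))$, even if the metric consists of at most $n$ equally spaced points on a line and is known in advance. The same bound holds for insertion-only algorithms that change at most $r$ edges in every update.
\end{theorem}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
\resizebox{\textwidth}{!}{
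\begin{tabular}{llccc}
\hline
Problem & Updates & Competitive ratio & Recourse & Source\\
\hline
Steiner tree & insertions & $O(1)$ & $O(1)$ worst case & \cite{GGK}\\
 & fully dynamic & $O(1)$ & $O(1)$ amortized & \cite{GK}\\
\hline
Steiner forest & insertions & $O((\log n)/\lambda)$ & $O(\lambda)$ amortized & \cite{LMST}\\
 & fully dynamic & $O(\log\log n)$ & $O(1)$ amortized & Theorem~\ref{thm:const}\\
 & fully dynamic & $\Theta(1+\log(\log n/\log r))$ & $r$ amortized & Theorems~\ref{thm:trade} and~\ref{thm:lower}\\
 & insertions & $\Omega(\log(\log n/\log r))$ & $r$ worst case & Theorem~\ref{thm:lower}\\
\hline
\end{tabular}}
\caption{\small Earlier results and ours. Our bounds concern randomized algorithms.}
\label{tab}
\end{table}

\paragraph{Trees vs.\ forests.}
Table~\ref{tab} shows that forests behave differently from trees. For forests, constant recourse gives asymptotically the same ratio as recourse $2^{\log^{0.99}n}$, and a constant ratio requires recourse $n^{\Omega(1)}$. In particular, the constant-competitive algorithm of~\cite{LMST} can neither be extended to deletions nor be made worst-case without polynomial recourse.

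\paragraph{Conceptual contribution and main insights.}
Our approach has parallels with the massively parallel minimum spanning tree algorithm of Oh and Shin~\cite{OS}. They give each point a threshold at which its neighborhood becomes crowded, and work locally below it. They charge the thresholds to disjoint pieces of an optimal tree, and pass a much smaller instance to the next phase. To keep the computation local, they cut their forest using shared random choices, so that the probability of a cut times its price can be charged to the weight of the forest. We use the idea of passing to a much smaller instance to save edge changes instead of communication rounds, and our notion of crowding and our random cutting resemble theirs.
\begin{itemize}
\item A terminal is handled locally at the scales where its neighborhood is not crowded. Here, crowded means that a short tree through the terminal carries much cost from far smaller scales.
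\item The crowded regions are served by a \emph{backbone}. It has so few edges, compared with the number of updates needed to make it outdated, that we can afford to recompute it.
\item The backbone must be cut where its support runs out. We cut it at one shared random threshold, so that a cut has probability at most the amount of support that disappears.
\end{itemize}
No theorem of~\cite{OS} is used as a black box. We also borrow several older ideas: packing balls at each scale~\cite{AAB,BC}, charging to moats~\cite{AKR,GW}, keeping a terminal active up to the length of its demand~\cite{KLS}, letting a tree reach as far as its mass pays for~\cite{BHM}, retaining deleted terminals~\cite{IW}, and partial rebuilding~\cite{BS}. Approximate $k$-MSTs were used for Steiner forest in~\cite{Gross}. The game behind our lower bound resembles the parking permit problem~\cite{Mey}.

\section{Preliminaries}\label{sec:prelim}
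Logarithms are binary, and we assume $n\ge16$. Each inserted demand creates two new \emph{terminals}; distinct terminals may occupy the same point. For a terminal $v$, let $\tau_v$ be the distance between the two terminals of its demand. Demands of length zero are ignored. We write $w(F)$ for the total length of an edge set $F$, and $\opt$ for the optimum of the current demands. For a mass function $\mu$ on terminals and a tree $Q$, we write $\mu(Q)$ for the total mass of the vertices of $Q$.

In the analysis, we regard every edge of the complete graph as a segment of its length, and extend $\dist$ to the points of these segments by shortest paths. The closed ball of radius $\rho$ around $x$ in this space is $B(x,\rho)$.

\begin{lemma}\label{lem:pack}
Let $S$ be a set of terminals with pairwise distances at least $\rho$. If $|S|\ge2$, every tree containing $S$ has length at least $\rho|S|/2$. If all $v\in S$ are current and have $\tau_v\ge\rho$, then $|S|\le2\opt/\rho$.
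\end{lemma}
\begin{proof}
The open balls of radius $\rho/2$ around the points of $S$ are disjoint. The tree, or the optimal forest, joins the center of each ball to a point outside it.
\end{proof}

\paragraph{Offline algorithms.}
We use two published results.

\begin{lemma}[\cite{AKR,GW}]\label{lem:gw}
A $2$-approximate Steiner forest can be computed in polynomial time.
\end{lemma}

\begin{lemma}[\cite{Garg}]\label{lem:garg}
Given a graph with nonnegative edge lengths and an integer $q$, a tree on at least $q$ vertices whose length is at most twice the minimum can be computed in polynomial time.
\end{lemma}

Replacing each point by copies at distance zero extends Lemma~\ref{lem:garg} to trees of mass at least $q$, for polynomially bounded integer masses. By adding sufficiently many copies of a point, we can also require the tree to contain that point.

\paragraph{Levels.}
For the upper bounds, we may assume that all demand lengths lie in $[n,n^2)$. Indeed, we run a separate, rescaled copy of the algorithm for each class of demands with lengths in $[n^j,n^{j+1})$. An update affects one copy. If $j^*$ is the highest nonempty class, the demands in classes up to $j^*-2$ have total length at most $n^{j^*}\le\opt$. Hence the optima of all classes sum to at most $3\opt$.

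We use the \emph{levels} $0,1,\ldots,K$, where $K=\lceil(\log n)/2\rceil$. Level $k$ has scale $\rho_k=16^k$, so $\rho_K\ge n^2$.

\section{Technical overview}
A simple solution picks, at every level $k$, a $\rho_k$-net of the terminals with $\tau_v\ge\rho_k$, and links nearby net points of equal or consecutive levels. Each net point pays $O(\rho_k)$, so each level costs $O(\opt)$. The total is $O(\log n)\cdot\opt$, because one path of the optimal forest may be paid for at every level.

To stop this, we record each payment as a mass $\rho_k$ on the net point. Fix a gap $g=\Theta(\log\log n)$. A terminal is \emph{dense} at level $k$ if a tree of length $\rho_k$ through it carries mass $\Omega(g\rho_k)$ from levels up to $k-g$. We choose net points only among terminals that are not dense. Then the total mass is $O(g)\cdot\opt$. Two issues remain: (i) the dense terminals must be served, and (ii) the nets change too quickly to be used in the solution.

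\paragraph{Resolving Issue (i): Cutting a backbone at random.}
Connecting the dense regions afresh at every level would again cost $O(\opt)$ per level. We instead build a fractional network. For the mass of each level and each of $O(\log K)$ densities $s$, we cover the trees of density $s$ by \emph{witness trees} and give these a share $s$. The fractional cost is $O(\log K)\cdot\opt$, and each dense terminal sees witnesses of total share at least $2$.

We then keep a backbone wherever the nearby share is at least a random number $\theta\in[1,2]$. The backbone pays for a stretch of a witness a second time only if it was cut there before. A cut happens only when an expiring witness moves the share across $\theta$, so its expected price is charged to that witness. The rounding therefore loses only a constant factor.

\paragraph{Resolving Issue (ii): Tokens.}
The nets serve only to define the backbone. The net of level $k$ needs refreshing once in about $\opt/(K\rho_k)$ updates. This affects the backbone from level $k+g$ upwards, where it has $O(K\cdot\opt/\rho_{k+g})$ edges. The gap makes the amortized cost constant.

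Away from the backbone, we use lazily maintained \emph{tokens}. A new terminal creates one token, at the highest level where nothing is near it. Tokens of deleted terminals are removed in bulk, and only when this lowers the number of tokens in proportion to the number of changed edges.

\paragraph{Roadmap.}
Section~\ref{sec:key} presents the two static subroutines. Section~\ref{sec:alg} proves Theorems~\ref{thm:const} and~\ref{thm:trade}, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Key ingredients: Witness trees and random cutting}\label{sec:key}

\subsection{Witness trees}
The first subroutine covers the dense trees of all scales at once.

\begin{lemma}\label{lem:witness}
Let $\mu$ be a nonnegative integer mass function of polynomially bounded total mass, and let $\eta>0$. In polynomial time, we can compute trees whose vertex sets partition the support of $\mu$ and which satisfy the following, where $\sigma(Z)=4\mu(Z)/\eta$.
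\begin{itemize}
\item[(i)] Every computed tree $Z$ has $w(Z)\le\sigma(Z)$.
\item[(ii)] If $\rho>0$ and a tree $Q$ has $w(Q)\le\rho$ and $\mu(Q)\ge\eta\rho$, then $Q$ shares a vertex with a computed tree $Z$ with $\sigma(Z)\ge\rho$.
\end{itemize}
\end{lemma}
\begin{proof}
For each integer $q\ge1$ up to the remaining mass, apply Lemma~\ref{lem:garg} to the remaining points of the support to get a tree of mass at least $q$. Take the largest $q$ for which this tree has length at most $4q/\eta$; the value $q=1$ always qualifies. Output that tree, remove its vertices, and repeat. This gives (i).

For (ii), let $S$ be the set of vertices of $Q$ with positive mass. Shortcutting a tour of $Q$ gives a tree on $S$ of length at most $2\rho\le2\mu(S)/\eta$. Thus $q=\mu(S)$ qualifies as long as all of $S$ remains. The first output tree $Z$ that meets $S$ therefore has $\mu(Z)\ge\mu(S)\ge\eta\rho$.
\end{proof}

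\subsection{Random cutting algorithm}
The input of the second subroutine, \textsc{RandomCutting}, is a finite family of trees called \emph{witnesses}. Each witness $Z$ has a \emph{share} $s(Z)>0$, a \emph{reach} $\sigma(Z)\ge w(Z)$, and a \emph{release level}. Let
\[
W=\sum_Z s(Z)\,\sigma(Z).
\]
A witness is \emph{active} at level $k$ if its release level is at most $k$ and $\sigma(Z)\ge\rho_k$. Let $U_k$ be the set of vertices of the witnesses released by level $k$. For $v\in U_k$, let $\varphi_k(v)$ be the total share of the witnesses that are active at level $k$ and have a vertex in $B(v,\rho_k)$.

\begin{definition}[Backbone]
A \emph{backbone} consists, for each level $k\in\{1,\ldots,K\}$, of a set $P_k$ of \emph{posts}, a partition of $P_k$ into $c_k$ \emph{groups}, and a set $E_k$ of at most $c_k$ edges, each of length at most $96\rho_k$. The posts of each group of level $k$ must be connected in $E_1\cup\cdots\cup E_k$.
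\end{definition}

\begin{lemma}\label{lem:cut}
\textsc{RandomCutting} draws a number $\theta$ uniformly from $[1,2]$ and computes a backbone whose level $k$ depends only on $\theta$ and the witnesses released by level $k$. Moreover:
\begin{itemize}
\item[(i)] every $v\in U_k$ with $\varphi_k(v)\ge2$ has $\dist(v,P_k)\le6\rho_k$;
\item[(ii)] $\rho_kc_k\le W$ for every $k$ and every $\theta$;
\item[(iii)] $\E\bigl[\sum_k\rho_kc_k\bigr]\le52W$.
\end{itemize}
\end{lemma}

\paragraph{Algorithm description.}
Let $P_0=\emptyset$. For $k=1,\ldots,K$, do the following, making all choices by a fixed order of the terminals.
\begin{enumerate}
\item Let $A_k=\{v\in U_k:\varphi_k(v)\ge\theta\}$, and start with $P_k=P_{k-1}\cap A_k$.
\item While some $v\in A_k$ has $\dist(v,P_k)>6\rho_k$, add $v$ to $P_k$.
\item The groups are the components of the graph on $P_k$ that joins posts at distance at most $6\rho_k$.
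\item For each pair of posts of $P_k$ at distance at most $6\rho_{k+1}=96\rho_k$, add their edge to $E_k$ unless they are already connected in $E_1\cup\cdots\cup E_k$.
\end{enumerate}

\paragraph{Analysis.}
A post added in Step~2 forms a group by itself. Every other group was connected by Step~4 of level $k-1$. Hence $|E_k|\le c_k$, and the output is a backbone. Property (i) follows from $\theta\le2$.

For (ii), pick one post from each group. Each picked post has $\varphi_k\ge1$. An active witness that contributes to $q$ of them has $q$ vertices at pairwise distances above $4\rho_k$, so $q\le\sigma(Z)/\rho_k$ by Lemma~\ref{lem:pack}. Multiplying by $s(Z)$ and summing gives (ii).

Property (iii) follows from the next two lemmas. The first bounds the price of the cuts. A \emph{scar} of level $j$ is a ball of radius $6\rho_j$, and its \emph{width} is $12\rho_j$.

\begin{lemma}\label{lem:scar}
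There is a family of scars, depending on $\theta$, with expected total width at most $24W$, such that for every $j<K$ and $v\in A_j\setminus A_{j+1}$, the ball $B(v,3\rho_j)$ lies in a scar of level $j$.
\end{lemma}
\begin{proof}
Fix $j$. A witness \emph{expires} at level $j$ if it is active at level $j$ but not at level $j+1$. For $v\in U_j$, let $e(v)$ be the contribution of the expiring witnesses to $\varphi_j(v)$. Scan $U_j$ in nonincreasing order of $e$. Assign each point to an earlier \emph{center} within distance $3\rho_j$ if there is one. Otherwise, make it a center and assign it to itself. For a center $z$, let $a(z)$ be the total share of the witnesses that are active at both levels $j$ and $j+1$ and have a vertex in $B(z,4\rho_j)$. None of these definitions depends on $\theta$.

Let $v$ be assigned to $z$. Then $\varphi_j(v)\le a(z)+e(z)$. Since $7\rho_j\le\rho_{j+1}$, we also have $\varphi_{j+1}(v)\ge a(z)$. Thus $v\in A_j\setminus A_{j+1}$ implies
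\[
a(z)<\theta\le a(z)+e(z).
\]
We make $B(z,6\rho_j)$ a scar when this event occurs, which has probability at most $e(z)$.

An expiring witness that contributes to $e(z)$ for $q$ centers has $q$ vertices at pairwise distances above $\rho_j$. Hence $q\le2\sigma(Z)/\rho_j$. The expected width of the scars of level $j$ is therefore at most $24\sum s(Z)\sigma(Z)$, summed over the witnesses expiring at level $j$. Each witness expires at most once.
\end{proof}

\begin{lemma}
For every $\theta$, we have $\sum_k\rho_kc_k\le4W+2\Delta$, where $\Delta$ is the total width of the scars.
\end{lemma}
\begin{proof}
The \emph{moat} of a group $C$ of level $k$ is the set of points $x$ with $\rho_k<\dist(x,C)\le2\rho_k$. Distinct groups of level $k$ are more than $6\rho_k$ apart. Hence their moats are more than $2\rho_k$ apart, and each point $x$ of such a moat has $\dist(x,P_k)>\rho_k$. A point of a moat is \emph{fresh} for it if the point lies in no moat of a lower level. Each point is fresh for at most one moat.

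For a scar of level $j$, consider the lowest level $k>j$ at which it meets a moat, if any. Its width is at most $3\rho_k/4$, so it meets exactly one moat of level $k$. We say that this moat \emph{claims} the scar.

We first show that every point $x$ of a moat of level $k$ is either fresh for it or lies in a scar that it claims. Suppose that $x$ is not fresh. Then there is a largest $j<k$ with $\dist(x,P_j)\le3\rho_j$. Let $v\in P_j$ be within distance $3\rho_j$ of $x$. We have $\dist(x,P_{j+1})>\rho_{j+1}$: this holds by the maximality of $j$ if $j+1<k$, and by the observation above if $j+1=k$. So $v\notin P_{j+1}$, and Step~1 gives $v\in A_j\setminus A_{j+1}$. By Lemma~\ref{lem:scar}, $x$ lies in a scar of level $j$. If this scar met a moat of a level $i$ with $j<i<k$, then $\dist(x,P_i)\le2\rho_i+3\rho_i/4$, contradicting the maximality of $j$. Hence our moat claims it.

Call a group of level $k$ \emph{scarred} if its moat claims scars of total width at least $\rho_k/2$. The scarred groups contribute at most $2\Delta$ to $\sum_k\rho_kc_k$.

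For any other group $C$ of level $k$, fix a post $v\in C$. Charge $s(Z)\rho_k$ to every witness $Z$ that contributes to $\varphi_k(v)$. These charges sum to at least $\rho_k$. There are two cases for a charged witness $Z$.
\begin{itemize}
\item Some point of $Z$ is farther than $2\rho_k$ from $C$. Then the $1$-Lipschitz function $\dist(\cdot,C)$ takes every value in $(\rho_k,2\rho_k]$ on $Z$. Its values on the claimed scars have measure below $\rho_k/2$. So the part of $Z$ that is fresh for this moat has length at least $\rho_k/2$. Such charges to $Z$ total at most $2s(Z)w(Z)$.
\item All of $Z$ is within distance $2\rho_k$ of $C$. This happens for at most one group per level, and only if $\rho_k\le\sigma(Z)$. Such charges to $Z$ total at most $2s(Z)\sigma(Z)$.
\end{itemize}
Since $w(Z)\le\sigma(Z)$, all charges sum to at most $4W$.
\end{proof}

This completes the proof of Lemma~\ref{lem:cut}.

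\section{Fully dynamic Steiner forest in general metrics}\label{sec:alg}

\subsection{Overall algorithm}
We measure a backbone by its own size and by the work that it leaves undone.

\begin{definition}[Load]
Given a backbone and a level $k\ge1$, let $p_k$ be the largest size of a set of current terminals $v$ with $\tau_v\ge\rho_k$ that are farther than $7\rho_k$ from each other and from $P_k$. Let $p_0$ be the number of current terminals, and let $c_0=0$. The \emph{load} of the backbone is $\Phi=\sum_{k=0}^K\rho_k(c_k+p_k)$.
\end{definition}

We have $\rho_kp_k\le2\opt$ for all $k$. This follows from Lemma~\ref{lem:pack} for $k\ge1$, and from the fact that every demand has length at least $n$ for $k=0$. Our backbone changes only through \emph{resets}. A reset at level $k\ge1$ replaces the levels $k,\ldots,K$, and its \emph{size} is $\opt/\rho_k$, where $\opt$ is the optimum after the update.

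\begin{lemma}\label{lem:backbone}
Let $g\ge1$ and $1\le b\le K$ be integers. We can maintain a backbone with at most one reset per update so that, after every update:
\begin{itemize}
\item[(i)] $\E[\Phi]=O(g+\log(2K/b))\cdot\opt$;
\item[(ii)] $\Phi=O(K^2)\cdot\opt$ for every outcome of the random choices;
\item[(iii)] the resets of the first $t$ updates have total size $O(K^216^{b-g}t)$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:tokens}
Given a backbone that undergoes at most one reset per update and satisfies (ii), we can deterministically maintain a feasible solution of length $O(\Phi)$. If the resets of the first $t$ updates have total size $S$, then $O(t+K^2S)$ edges change during these updates.
\end{lemma}

Both algorithms take polynomial time per update.

\begin{proof}[Proof of Theorems~\ref{thm:const} and~\ref{thm:trade} assuming Lemmas~\ref{lem:backbone} and~\ref{lem:tokens}]
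The two lemmas give ratio $O(g+\log(2K/b))$ and amortized recourse $O(1+K^416^{b-g})$. For Theorem~\ref{thm:const}, take $b=1$ and $g=1+\lceil\log K\rceil$.

For Theorem~\ref{thm:trade}, let $C$ be a sufficiently large constant. If $r<CK^8$, then $\log\log n=O(1+\log(\log n/\log r))$, and Theorem~\ref{thm:const} suffices. Otherwise, take $g=1$ and $b=\lfloor(\log r)/8\rfloor$. The recourse is $O(K^4\sqrt r)$, which is at most $r$, and $K/b=O(\log n/\log r)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:backbone}: Maintaining a light backbone}
Split the levels $1,\ldots,K$ into $L=\lceil K/b\rceil$ \emph{batches} of at most $b$ consecutive levels. Each level $k$ stores a set $N_k$ of terminals. Let $\mu_k$ put mass $\rho_k$ on each point of $N_k$. Initially all sets are empty.

\paragraph{Building a batch.}
We process the levels $k$ of the batch in increasing order. For every current terminal $v$ with $\tau_v\ge\rho_k$, we use Lemma~\ref{lem:garg} to find a tree containing $v$ whose mass under $\sum_{j\le k-g}\mu_j$ is at least $5g\rho_k$. We call $v$ \emph{dense} at level $k$ if such a tree exists and the one found has length at most $\rho_k$. Among the terminals tested that are not dense, let $N_k$ be a maximal set with pairwise distances above $\rho_k$.

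Let $\mu$ be the sum of $\mu_k$ over the batch. For each power of two $s$ with $1/(2L)<s\le2$, we apply Lemma~\ref{lem:witness} to $\mu$ with $\eta=gs$. Each resulting tree $Z$ becomes a witness with share $s$ and reach $\sigma(Z)$. Its release level is $a+g$, where $a$ is the lowest level of the batch.

\paragraph{Rebuilding.}
The backbone is the output of \textsc{RandomCutting} on the witnesses of all batches, with $\theta$ drawn once at the start. Let $u_k$ be the number of updates since the batch of level $k$ was last built. After each update, we compute a value $\Lambda\in[\opt/2,\opt]$ by Lemma~\ref{lem:gw}. A batch with highest level $h$ is \emph{overdue} if $u_h\rho_h>\Lambda/K$. We rebuild the lowest overdue batch, if any, and then all higher batches. If its lowest level is $a$, this is a reset at level $a+g$; the backbone does not change if $a+g>K$. Afterwards,
\begin{equation}\label{eq:stale}
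\sum_{k=1}^Ku_k\rho_k\le\opt.
\end{equation}
The schedule, the sets $N_k$, and the witnesses do not depend on $\theta$. Thus Lemma~\ref{lem:cut}(iii) applies at every fixed time.

\begin{lemma}\label{lem:mass}
After every update, $\sum_k\rho_k|N_k|\le50g\cdot\opt$.
\end{lemma}
\begin{proof}
At most $2u_k$ points of $N_k$ have been deleted. By~\eqref{eq:stale}, they contribute at most $2\opt$.

Now fix a tree $T$ of the current optimal forest. Using a tour of $T$, give its terminals positions in $[0,2w(T))$ so that the distance of two terminals is at most the difference of their positions. A \emph{$k$-cell} is an interval $[z\rho_k/2,(z+1)\rho_k/2)$ with $z\in\mathbb Z$. It contains at most one point of $N_k$, and we \emph{mark} it if it contains one. In that case $\rho_k\le w(T)$. The cells form a laminar family, so the maximal marked cells are disjoint and have total length at most $4w(T)$.

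Let $J$ be a maximal marked cell, of level $k$, containing $v\in N_k$. The terminals in $J$, and any subset of them, lie on a path of length at most $\rho_k/2$. The terminal $v$ was not dense when $N_k$ was built, and the lower levels have not changed since. So the levels up to $k-g$ put mass less than $5g\rho_k$ in $J$. Each level $j$ with $k-g<j\le k$ puts mass at most $\rho_j$ in each $j$-cell, and thus at most $\rho_k$ in $J$. Altogether, the levels up to $k$ put mass at most $6g\rho_k$ in $J$, which is $12g$ times its length.

Every marked $j$-cell lies in a maximal marked cell of level at least $j$. Hence the terminals of $T$ have total mass at most $48g\cdot w(T)$. Summing over $T$ proves the lemma.
\end{proof}

For each of the $O(\log(2L))$ values of $s$, the witnesses of share $s$ contribute $(4/g)\sum_k\rho_k|N_k|$ to $W$. Therefore
\begin{equation}\label{eq:W}
W=O(\log(2L))\cdot\opt.
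\end{equation}

\begin{lemma}\label{lem:residual}
For every $k\ge1$, we have $p_k\le|N_k|+2u_k$.
\end{lemma}
\begin{proof}
We first show that a terminal $v$ found dense at level $k$ is within distance $7\rho_k$ of $P_k$. Let $Q$ be the tree found for $v$. Consider the batches that contain a level at most $k-g$; their witnesses are released by level $k$. Write the mass that batch $i$ puts on $Q$ as $x_i\,g\rho_k$. Then $\sum_ix_i\ge5$, so the terms with $x_i\ge1/L$ sum to at least $4$.

For each such term, let $s_i$ be the largest power of two not exceeding $\min\{x_i,2\}$. Either $s_i=2$ or $s_i>x_i/2$, so $\sum_is_i\ge2$. By Lemma~\ref{lem:witness}(ii), batch $i$ has a witness of share $s_i$ and reach at least $\rho_k$ that shares a vertex with $Q$. Let $y$ be one of these shared vertices. Since $w(Q)\le\rho_k$, we have $\varphi_k(y)\ge2$. Lemma~\ref{lem:cut}(i) gives $\dist(v,P_k)\le\rho_k+6\rho_k$.

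Now take a set attaining $p_k$. At most $2u_k$ of its terminals were inserted after $N_k$ was built. Each of the others is not dense, and so is within distance $\rho_k$ of a point of $N_k$. These points of $N_k$ are distinct.
\end{proof}

Property (i) of Lemma~\ref{lem:backbone} now follows: $\E[\sum_k\rho_kc_k]=O(\log(2L))\cdot\opt$ by Lemma~\ref{lem:cut}(iii) and~\eqref{eq:W}, and $\sum_k\rho_kp_k=O(g)\cdot\opt$ by Lemmas~\ref{lem:mass} and~\ref{lem:residual} and~\eqref{eq:stale}. Property (ii) follows from Lemma~\ref{lem:cut}(ii), \eqref{eq:W}, and $\rho_kp_k\le2\opt$.

For (iii), consider a reset caused by a batch with levels $a,\ldots,h$. Since this batch is overdue, the size of the reset is
\[
\opt/\rho_{a+g}\le2Ku_h\rho_h/\rho_{a+g}\le2K\cdot16^{b-g}u_h.
\]
The counter $u_h$ then returns to zero. So each update is counted at most once for each of the $L\le K$ batches. This proves Lemma~\ref{lem:backbone}.

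\subsection{Proof of Lemma~\ref{lem:tokens}: Connecting terminals with tokens}
A \emph{token} is a pair $(v,k)$ of a terminal and a level, located at $v$. It is \emph{live} while $v$ is current, and a \emph{ghost} afterwards. A \emph{node} of level $k$ is a token of level $k$, live or not, or a group of level $k$. Let $n_k$ be the number of tokens of level $k$, and let $n_{-1}=c_{-1}=0$.

A terminal $v$ is \emph{covered} at level $k\ge1$ if some node of level $k$ has a point within distance $7\rho_k$ of $v$. No terminal is covered at level $0$. Let $\mathrm{top}(v)$ be the largest $k$ with $\rho_k\le\tau_v$. Let $k(v)$ be the largest $k\le\mathrm{top}(v)$ such that the token $(v,k)$ exists or $v$ is not covered at level $k$. To \emph{settle} $v$ is to create the token $(v,k(v))$ if it does not exist. After that, creating tokens for other terminals does not change $k(v)$.

We also maintain a forest of \emph{links} on the nodes. A link stands for a shortest edge between its two nodes. The solution consists of these edges and the edges of the backbone.

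\paragraph{Algorithm description.}
After each update, we perform the following steps.
\begin{enumerate}
\item If the backbone is reset at level $k$, discard all old nodes of level at least $k$ with their links, and add the new groups.
\item Settle all current terminals, one at a time.
\item A \emph{cleanup} at level $k$ discards the ghosts of level at least $k$ with their links, and then repeats Step~2. Let $G_k$ be the number of these ghosts. Let $Y_k$ be the number of live tokens of level at least $k$ that there would be after the cleanup. While some level $k$ satisfies
\begin{equation}\label{eq:clean}
G_k>2Y_k+\frac{n_{k-1}}{32}+\sum_{j\ge k-1}c_j,
\end{equation}
perform a cleanup at that level.
\item For each current terminal $v$, form a \emph{chain} consisting of the token $(v,k(v))$ and one node covering $v$ at each level in $(k(v),\mathrm{top}(v)]$. Consider each pair of consecutive nodes of a chain, and, for each demand, the pair of last nodes of its two chains. Link each such pair unless it is already connected by links.
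\end{enumerate}
A cleanup at level $k$ keeps all live tokens and does not affect coverage below level $k$. So the tokens that it creates have level at least $k$, and there are at most $Y_k<G_k/2$ of them. In particular, Step~3 terminates.

\paragraph{Feasibility and cost.}
Each group is connected by backbone edges, so Step~4 makes the solution feasible. Consecutive nodes of a chain, at levels $k-1$ and $k$, are within distance $14\rho_k$. The last nodes for a demand have a common level $k$ and are within distance $14\rho_k+\rho_{k+1}=30\rho_k$. Thus the length of a link is at most a constant times the scale of either end. Rooting the forest and charging each link to its child, we see that the solution has length $O(\sum_k\rho_k(n_k+c_k))$.

A token of level $k\ge1$ is created only at a terminal that is not covered at level $k$, and it is discarded whenever $P_k$ is replaced. So there are always at most $p_k$ live tokens of level $k$, and the same holds for $k=0$. Hence $Y_k\le\sum_{j\ge k}p_j$. After Step~3, inequality~\eqref{eq:clean} fails at every level, and so
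\[
n_k\le G_k+Y_k\le3\sum_{j\ge k}p_j+\frac{n_{k-1}}{32}+\sum_{j\ge k-1}c_j.
\]
Multiplying by $\rho_k$ and summing gives $\sum_k\rho_kn_k\le O(\Phi)+\frac12\sum_k\rho_kn_k$. Therefore, at the end of each update,
\begin{equation}\label{eq:nodes}
\sum_k\rho_k(n_k+c_k)=O(\Phi)=O(K^2)\cdot\opt.
\end{equation}

\paragraph{Recourse.}
Let $X$ be the number of nodes created during the first $t$ updates. We first show that $X=O(t+K^2S)$. Without a reset, Step~2 creates tokens only for the at most two new terminals. A reset at level $k$ creates $O(K^2\opt/\rho_k)$ groups by~\eqref{eq:nodes}. In the following Step~2, an old terminal receives a token only if it has just lost a token of level at least $k$, or if the new token has level at least $k$. The live tokens of level $j\ge1$ are pairwise more than $\rho_j$ apart, both before and after the reset. By Lemma~\ref{lem:pack}, each of the two cases occurs $O(\opt/\rho_k)$ times. Finally, cleanups create at most half as many nodes as they discard. Thus $X\le O(t+K^2S)+X/2$, as required.

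Next we count discarded links. The links form a forest and join equal or consecutive levels. So a reset or cleanup at level $k$ discards at most as many links as there are nodes of level at least $k-1$. For a cleanup, this number is at most $33G_k$ by~\eqref{eq:clean}, which sums to at most $33X$. For a reset, each such node is either discarded during this update, or has level $k-1$ and survives the update. Nodes of the first kind total at most $X$ over all resets. By~\eqref{eq:nodes}, there are $O(K^2\opt/\rho_k)$ nodes of the second kind.

Hence $O(t+K^2S)$ links are discarded, and at most $X$ remain. The number of backbone edges ever inserted is at most the number of groups created. This proves Lemma~\ref{lem:tokens}.

\section{A matching lower bound on the line}\label{sec:lower}
We insert demands in rounds, from many short ones to a few long ones. A later round is too small to let the algorithm rewire the edges of an earlier one. So the algorithm must decide whether to bridge the gaps at a scale before it learns where the longer demands lie. In this section, $|A|$ denotes the measure of a set $A\subseteq[0,1]$.

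\subsection{Overall construction}
Take a complete binary tree of height $h\ge1$ with $m=2^h$ leaves, and number its nodes $1,\ldots,2m-1$ in postorder. Let $f(a)$ be the smallest number in the subtree of $a$, which is its leftmost leaf. Let $M$ be the smallest power of two with $M\ge160rm^2$, and put $\lambda_i=M^{-2(2m-1-i)}$. An \emph{$i$-cell} is an interval $[z\lambda_i,(z+1)\lambda_i)\subseteq[0,1)$ with $z\in\mathbb Z$. An \emph{$i$-block} is the union of the $i$-cells with indices $2z$ and $2z+1$. The metric consists of the multiples of $\lambda_1$ in $[0,1]$.

Each non-root node $i$ has an independent uniform bit $\beta_i$. The region of the root is $[0,1)$. The region $R_i$ of any other node $i$ is the union of the $i$-cells in the region of its parent whose index has parity $\beta_i$. For a leaf $i$, each $i$-cell in $R_i$ gives a demand between its endpoints. Let $D_i=R_i$ for leaves and $D_i=\emptyset$ for other nodes. Then $\sum_i|D_i|=1$. Let $d_j$ be the number of demands of the $j$th leaf. It does not depend on the bits, and $d_j/d_{j+1}\ge2$ is an integer.

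\begin{lemma}\label{lem:optsmall}
The optimum for the demands of all leaves satisfies $\E[\opt]\le4/(h+4)$.
\end{lemma}
\begin{proof}
We have $\opt\le|\bigcup_iD_i|$. Let $q_h$ be the probability that a fixed point lies in this union. It is the survival probability of a critical branching process, and we repeat the classical estimate. We have $q_0=1$ and $q_{h+1}=1-(1-q_h/2)^2=q_h(1-q_h/4)$. Thus $1/q_{h+1}\ge1/q_h+1/4$.
\end{proof}

The next lemma describes the game that the algorithm faces. One should think of $H_i$ as the part of the line that is connected at scale $\lambda_i$.

\begin{lemma}\label{lem:game}
Let $H_0=\emptyset$, and for $1\le i\le2m-2$ let $H_i$ be a random union of $i$-blocks. Suppose that, for each non-root node $a$ with parent $p$, the bit $\beta_a$ is independent of $(H_{f(a)-1},R_p)$. Then
\[
\E\Bigl[\sum_{i=1}^{2m-2}|(H_i\cup D_i)\setminus H_{i-1}|\Bigr]\ge\frac12.
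\]
\end{lemma}

To relate solutions to this game, let $F$ be an edge set. Let $F[i]$ consist of its edges of length at most $M\lambda_i$, and let $F[0]=\emptyset$. The \emph{span} of a component is the smallest interval containing it. Let $V_i(F)$ be the union of the spans of length at least $\lambda_i$ of the components of $F[i]$. Let $T_i(F)\subseteq V_i(F)$ be the union of those of length above $M\lambda_i$, and let $T_0(F)=\emptyset$.

\begin{lemma}\label{lem:spans}
The following hold for $1\le i\le2m-2$.
\begin{itemize}
\item[(i)] $|V_i(F)\setminus T_{i-1}(F)|\le3\,w(F[i]\setminus F[i-1])$.
\item[(ii)] If $F$ connects all demands, then $|D_i\setminus V_i(F)|\le2w(F)/M$.
\item[(iii)] Adding or removing one edge changes $T_i(F)$ by a set of measure at most $3M\lambda_i$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The case $i=1$ is immediate. For $i>1$, consider a component of $F[i]$ whose span has length at least $\lambda_i>M\lambda_{i-1}$. If it is a component of $F[i-1]$, its span lies in $T_{i-1}(F)$. Otherwise, its span is covered by its edges outside $F[i-1]$ and the spans of the components of $F[i-1]$ at their ends. Each of these spans lies in $T_{i-1}(F)$ or is shorter than the edge.

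(ii) Suppose that a demand cell $[u,v)$ of leaf $i$ is not contained in $V_i(F)$. Then the rightmost point of the component of $u$ in $F[i]$ lies in $[u,v)$. This component misses $v$, so it is incident to an edge longer than $M\lambda_i$. Distinct cells give distinct components, and there are at most $w(F)/(M\lambda_i)$ such edges.

(iii) Adding an edge to $F[i]$ can only enlarge $T_i(F)$. It adds at most the edge itself and two spans of length at most $M\lambda_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower} assuming Lemma~\ref{lem:game}]
The update sequence is generated by the call \textsc{Visit}$(1)$, where \textsc{Visit}$(j)$ does the following.
\begin{enumerate}
\item Draw fresh bits for the non-root nodes whose leftmost leaf is the $j$th leaf.
\item Insert the demands of the $j$th leaf.
\item If $j<m$, call \textsc{Visit}$(j+1)$ exactly $d_j/d_{j+1}$ times.
\item Delete the demands of the $j$th leaf.
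\end{enumerate}
There are $d_1/d_j$ calls of \textsc{Visit}$(j)$, and $2md_1$ updates in total.

Choose a call of \textsc{Visit}$(m)$ uniformly at random, independently of everything else. It lies within one call of each \textsc{Visit}$(j)$. We call these calls \emph{chosen}, and let $\beta_i$ denote the bits that they draw. Let $F=F_m$ be the solution after Step~2 of the chosen \textsc{Visit}$(m)$. For $j<m$, let $F_j$ be the solution just before the chosen \textsc{Visit}$(j+1)$ starts. All changes between $F_j$ and $F$ occur during that call, which is uniform among $d_1/d_{j+1}$ disjoint calls. Hence $F_j$ and $F$ differ in at most $2rm\,d_{j+1}$ edges in expectation.

For $1\le i\le2m-2$, let $j$ be the number of leaves numbered at most $i$, and let $H_i$ be the union of the $i$-blocks contained in $T_i(F_j)$. The set $H_{f(a)-1}$ is determined before $\beta_a$ is drawn, and $R_p$ depends only on other bits. So Lemma~\ref{lem:game} applies.

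The set $T_i(F_j)$ consists of at most $1/(M\lambda_i)$ intervals, and thus $|T_i(F_j)\setminus H_i|\le4/M$. If $j<m$, then $d_{j+1}\le1/\lambda_{i+1}=1/(M^2\lambda_i)$. With Lemma~\ref{lem:spans}(iii), we obtain
\[
\E\,|H_i\mathbin{\triangle}T_i(F)|\le\frac4M+\frac{6rm}M\le\frac{10rm}M.
\]
The set $(H_i\cup D_i)\setminus H_{i-1}$ is covered by the four sets $V_i(F)\setminus T_{i-1}(F)$, $D_i\setminus V_i(F)$, $H_i\setminus T_i(F)$, and $T_{i-1}(F)\setminus H_{i-1}$. Summing over $i$ and using Lemmas~\ref{lem:game} and~\ref{lem:spans} gives
\[
\frac12\le\Bigl(3+\frac{2m}M\Bigr)\E[w(F)]+\frac{40rm^2}M\le4\,\E[w(F)]+\frac14.
\]
So $\E[w(F)]\ge1/16$, and the competitive ratio is at least $(h+4)/64$ by Lemma~\ref{lem:optsmall}.

The number of points and the number of simultaneous demands are at most $M^{4m}$. Since $M\le320rm^2$, we have $\log M\le12m\log r$. It therefore suffices that $48m^2\le\log n/\log r$, which allows $h\ge\frac12\log(\log n/\log r)-4$. If no $h\ge1$ is allowed, the theorem is trivial.

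For the insertion-only statement, insert the demands of the leaves once, in order, and let $F_j$ be the solution after the $j$th leaf. Then $F_j$ and $F_m$ differ in at most $r\sum_{j'>j}d_{j'}\le2rd_{j+1}$ edges, and the same proof applies.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:game}: Bridging gaps does not pay}
For a non-root node $a$ with parent $p$, define
\begin{align*}
\mathrm{in}(a)&=\E\,|H_{f(a)-1}\cap R_p|, &
\mathrm{paid}(a)&=\E\sum_{i=f(a)}^a|(H_i\setminus H_{i-1})\cap R_p|,\\
\mathrm{out}(a)&=\E\,|H_a\cap R_p|, &
\mathrm{saved}(a)&=\E\sum_{i=f(a)}^a|D_i\cap H_{i-1}|.
\end{align*}
By the independence of $\beta_a$, the sets $R_a$ and $R_p\setminus R_a$ each contribute half of $\mathrm{in}(a)$. Since $H_a\cap R_p$ is a union of $a$-blocks, they also each contribute half of $\mathrm{out}(a)$. Let $\mathrm{side}(a)$ be the contribution of $R_p\setminus R_a$ to $\mathrm{paid}(a)$. A point of $H_a\setminus H_{f(a)-1}$ lies in $H_i\setminus H_{i-1}$ for some $f(a)\le i\le a$, so
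\begin{equation}\label{eq:side}
\mathrm{out}(a)-\mathrm{in}(a)\le2\,\mathrm{side}(a).
\end{equation}

We prove by induction on the height of $a$ that
\begin{equation}\label{eq:ind}
2\,\mathrm{saved}(a)\le\mathrm{in}(a)+2\,\mathrm{paid}(a)-2\,\mathrm{side}(a).
\end{equation}
For a leaf, $2\,\mathrm{saved}(a)=\mathrm{in}(a)$ and $\mathrm{side}(a)\le\mathrm{paid}(a)$.

Now let $x$ and $y$ be the left and right children of some node. We apply~\eqref{eq:ind} to both, together with~\eqref{eq:side} for $x$ and $\mathrm{side}(y)\ge0$. Since $f(y)=x+1$, we have $\mathrm{out}(x)=\mathrm{in}(y)$, and these two terms cancel. This gives
\begin{equation}\label{eq:pair}
\mathrm{saved}(x)+\mathrm{saved}(y)\le\mathrm{in}(x)+\mathrm{paid}(x)+\mathrm{paid}(y).
\end{equation}
Suppose that their parent $a$ is not the root. Then the left-hand side is $\mathrm{saved}(a)$, and $\mathrm{in}(x)=\mathrm{in}(a)/2$. The payments of $x$ and $y$ are made within $R_a$, so $\mathrm{paid}(x)+\mathrm{paid}(y)\le\mathrm{paid}(a)-\mathrm{side}(a)$. This proves~\eqref{eq:ind}.

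Finally, apply~\eqref{eq:pair} to the children of the root, where $\mathrm{in}(x)=0$. It shows that $\E\sum_i|D_i\cap H_{i-1}|\le\pi$, where $\pi=\E\sum_i|H_i\setminus H_{i-1}|$. Since $\sum_i|D_i|=1$, the expectation in the lemma is at least $\max\{\pi,1-\pi\}\ge1/2$. \qed

\section{Conclusion}
We have shown that the optimal randomized competitive ratio for fully dynamic Steiner forest with amortized recourse $r$ is $\Theta(1+\log(\log n/\log r))$, for all $r$ between a sufficiently large constant and $n$. We do not resolve the following questions.
\begin{itemize}
\item \textbf{Worst-case recourse.} A single reset may change many edges. Can ratio $O(\log\log n)$ be achieved with $O(1)$ changes in every update?
\item \textbf{Update time.} Our algorithms run offline approximation algorithms after each update. Can the same guarantees be achieved with sublinear update time in Euclidean or doubling spaces?
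\item \textbf{Other requirements.} Does the same trade-off hold for prize-collecting Steiner forest or for higher connectivity requirements?
\end{itemize}

\section*{AI methodology}
This paper, including its proofs, was produced by an AI system (Claude). It has not been refereed.

\end{document}
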